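\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\t}{\mathfrak{t}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\RHom}{R\mathscr{H}om_\pi}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\newtheorem{result}{Theorem}
\renewcommand*{\theresult}{\Alph{result}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[S-duality for superconformal QCD on surfaces]{Monopole contributions and S-duality for superconformal QCD on surfaces}
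\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $\mathrm{SU}(r)$ gauge theory with $2r$ flavours on a projective surface with $H^1(\O_S)=0$ and $p_g>0$. As in Vafa-Witten theory, the partition function is the sum of an instanton contribution and of monopole contributions. We evaluate all of them, in every rank, and prove that their sum is a rational function of the instanton parameter $q$ which satisfies the S-duality $q\mapsto 1/q$. In rank $2$ we also prove invariance under $q\mapsto 1-q$ combined with $\mathrm{Spin}(8)$ triality. For these partition functions, this establishes the $\mathrm{SL}_2(\ZZ)$ duality proposed by Seiberg and Witten in 1994.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{S-duality on surfaces}
Vafa and Witten \cite{VW} turned the S-duality of $\mathcal N=4$ Yang-Mills theory into a prediction about moduli of instantons. In the algebraic formulation of Tanaka and Thomas \cite{TT}, the partition function of a surface has an instanton branch and a monopole branch, and the duality mixes the two. Laarakker \cite{L} expressed the contributions of Higgs pairs with rank one weight spaces through Seiberg-Witten invariants and universal series. In rank $2$ these series were recently determined in \cite{AKL}.

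In the same year as \cite{VW}, Seiberg and Witten \cite{SW} proposed a second exact $\mathrm{SL}_2(\ZZ)$ duality. It concerns $\mathrm{SU}(2)$ gauge theory with four flavours, and acts on the flavours by the triality of $\mathrm{Spin}(8)$. A part of it is expected to survive for $\mathrm{SU}(r)$ with $2r$ flavours, the theory known as superconformal QCD \cite{APS}. In Gaiotto's picture \cite{Ga}, the duality of \cite{VW} belongs to the once-punctured torus and that of \cite{SW} to the four-punctured sphere. We prove the second one for the partition functions of surfaces with a holomorphic $2$-form, in the setting of \cite{L}.

\subsection{The partition function}
Let $S$ be a smooth connected complex projective surface with
\[H^1(\O_S)=0\quad\text{and}\quad p_g(S)>0\,.\]
Write $K=K_S$ and $\chi=\chi(\O_S)$, and identify line bundles with their first Chern classes. Fix $r\geq2$, a line bundle $\xi$, and line bundles $n=(n_1,\ldots,n_{2r})$.

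The fields of the theory are a sheaf $E$ of rank $r$ and determinant $\xi$, with maps $\O(n_f)\to E\to\O(n_f+K)$. A torus of rank $2r$ scales the maps. Its equivariant parameters $m=(m_1,\ldots,m_{2r})$ are called \emph{masses}. The fixed loci are indexed by subsets $I\subset\{1,\ldots,2r\}$ with $|I|<r$, and involve sheaves
\[E=F\oplus\bigoplus_{g\in I}I_{Z_g}(n_g+\beta_g)\,,\qquad Z_g\in S^{[k_g]}\,,\]
with $F$ in a moduli space $M$ of semistable sheaves of rank $r-|I|$. The \emph{instanton branch} is $I=\emptyset$, and the others are the \emph{monopole branches}. The partition function is the sum over all branches and all Chern classes
\begin{equation}\label{EqZ}
\Z(\xi,n;m,q)=\pm\sum\big((-1)^rq\big)^{c_2(E)}\int_{M\times\prod_g S^{[k_g]}}\frac{\prod_{g\in I}\SW(\beta_g)\,e\big(\O(\beta_g)^{[k_g]}\big)}{e(N)}\,,
\end{equation}
where $N$ is the moving part of $\sum_f R\mathrm{Hom}(\O(n_f),E)-R\mathrm{Hom}(E,E)$. The details and the overall sign are in Section~\ref{SecInt}. The instanton term is a generating series of virtual Segre integrals, as in \cite{GK}.

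\begin{remark}
For one flavour, Kool, Manschot and Thomas \cite{KMT} construct a moduli space of these fields with a virtual cycle. In rank $2$ they show that its monopole loci add up to a sum of this form, in which no stability condition on $\beta$ remains. We take the localization sum \eqref{EqZ} as the definition, and do not construct a moduli space for several flavours.
\end{remark}

\subsection{Results}
Consider the following equations for $(\lambda,b_1,\ldots,b_{2r})\in(\CC^*)^{2r+1}$:
\begin{equation}\label{EqVacIntro}
m_f=\lambda\Big(b_f+b_f^{-1}-\frac1r\sum_g b_g\Big)\quad(f=1,\ldots,2r)\,,\qquad b_1\cdots b_{2r}=q\,.
\end{equation}

\begin{result}\label{ThmA}
For generic $m$, the series $\Z$ is the expansion of a rational function of $q$ with no poles outside $\{0,1,\infty\}$. It is given by
\[\Z(\xi,n;m,q)=\tfrac12\,q^{\xi(\xi-K)/2}\sum_{(\lambda,b)}W(\lambda,b)\,,\]
where the sum runs over the solutions of \eqref{EqVacIntro}, and $W$ is the explicit function \eqref{EqW}. The branch $I$ is the sum over those solutions for which, as $q\to0$, one has $b_f\to\infty$ exactly when $f\in I$.
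\end{result}

\begin{result}[S-duality]\label{ThmB}
Put $\xi'=\sum_fn_f+rK-\xi$ and $m'_f=m_f-\frac1r\sum_gm_g$. Then
\[\Z(\xi',n;m',q^{-1})=\pm\,q^{p}\,(1-q)^{(\xi'-\xi)K}\,\Z(\xi,n;m,q)\,,\]
where $2p=\sum_fn_f(n_f+K)-\xi'(\xi'+K)-\xi(\xi-K)$.
\end{result}

Tensoring $E$ and all the $\O(n_f)$ by one line bundle multiplies $\Z$ by a sign and a power of $q$ (Lemma~\ref{LemTwist}). So we lose nothing by assuming $n_1=0$.

\begin{result}[Triality]\label{ThmC}
Let $r=2$ and $n_1=0$. Put
\[T=\frac12\begin{pmatrix}1&1&1&1\\1&1&-1&-1\\1&-1&1&-1\\1&-1&-1&1\end{pmatrix},\qquad
\begin{aligned}
\xi''&=2\xi-K-n_2-n_3-n_4\,,\\
n''_1&=0\,,\\
n''_f&=\xi-K-n_g-n_h\quad(\{f,g,h\}=\{2,3,4\})\,.
\end{aligned}\]
Then
\[\Z(\xi'',n'';Tm,1-q)=\pm\,\Z(\xi,n;m,q)\,.\]
\end{result}

The signs in Theorems~\ref{ThmB} and~\ref{ThmC} are independent of $m$ and $q$. For $r=2$, substitute the modular lambda function for $q$. Then $\Z$ is a weakly holomorphic modular function for $\Gamma(2)$ by Theorem~\ref{ThmA}. The other two theorems give its behaviour under generators of $\mathrm{SL}_2(\ZZ)/\Gamma(2)\cong S_3$, which acts on the masses by triality. This is the duality of \cite{SW}.

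\subsection{Earlier work}
Physical evaluations of these partition functions in rank $2$ can be found in \cite{MMP,AFM,FuM}, and for $\mathrm{SU}(r)$ without flavours in \cite{MM}. Furrer and Singh \cite{FS} give a physical derivation for the instanton branch with fewer than $2r$ flavours. They list the superconformal case and the monopole branches as open problems. Higher rank and several flavours are also posed as problems in \cite{KMT}. Evidence for triality from toric localization appears in \cite{DM}.

We deduce Theorem~\ref{ThmA} from a formula for arbitrary flavours (Theorem~\ref{ThmMain}), proved by induction on the rank. The proof uses several ideas from elsewhere.
\begin{itemize}
\item The induction rests on Mochizuki's formula \cite{Mo}. Moving his residue along a family of degenerate Seiberg-Witten curves is the idea of G\"ottsche, Nakajima and Yoshioka \cite{GNY}, who used it in rank $2$. The role of Noether's inequality goes back to \cite{MMP}.
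\item The parametrization of these curves is known in physics \cite{DJ}, as is the passage between branches by moving a point from one sheet to the other \cite{CSW}.
\item Monopole contributions are reduced to symmetric powers of curves, as in \cite{OP,GKL}.
\item Rank one is solved with Nekrasov's loop equation \cite{N}. For a single mass, these are the series studied in \cite{GM,GMW}.
\end{itemize}

\subsection{A special case}
Let $S$ be minimal of general type, and take $r=2$, $n=0$ and $\xi=K$. Both dualities preserve these data, and $c_2\geq0$ on all branches. Hence $\Z$ is regular at $q=0$ and $q=1$, and is a polynomial of degree at most $K^2$. In other words, the instanton and monopole contributions cancel for every $c_2>K^2$.

Suppose that $K^2=\chi=2$. Write $D_g=\prod_{f\neq g}(m_g^2-m_f^2)$, $A(m)=\sum_gm_g^4/D_g^2$ and $B(m)=m_1m_2m_3m_4\sum_g1/D_g^2$. Computing two terms directly from \eqref{EqZ}, and the third from the proof of Theorem~\ref{ThmB}, we find
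\[\pm\tfrac1{32}\,\Z=A(m)-\big(A(m)+B(m)\big)q+A(m')q^2\,.\]
Theorem~\ref{ThmC} then asserts that $\pm A(Tm)=A(m')-B(m)$. At $m=(7,5,3,1)$, after multiplication by $46080^2$, this reads $10752=24612-13860$.

\section{Tautological integrals}\label{SecInt}

\subsection{Seiberg-Witten invariants}
We use the conventions of \cite{Mo,L}. Only finitely many $\beta$ have $\SW(\beta)\neq0$, and they satisfy
\begin{equation}\label{EqSW}
\beta^2=\beta K\,,\qquad \SW(K-\beta)=(-1)^\chi\,\SW(\beta)\,.
\end{equation}
The element $\sum_\beta\SW(\beta)e^\beta$ of the group ring of $H^2(S,\ZZ)$ is known \cite{FM,DKO,CK}. A blow-up with exceptional curve $E$ multiplies it by $1+e^E$. It equals $1+(-1)^\chi e^K$ for a minimal surface of general type, and $1$ for a K3 surface. For a minimal elliptic surface with fibre $F$ and multiple fibres $d_iF_i$, it equals
\[(1-e^F)^{\chi-2}\prod_i\big(1+e^{F_i}+\ldots+e^{(d_i-1)F_i}\big)\,.\]

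\subsection{The integrals}
Fix a polarization. Let $M(r,\xi,c_2)$ be the stack of Gieseker semistable sheaves with an isomorphism $\det\cong\xi$. Mochizuki \cite[Chapter 7]{Mo} defines the integral over this stack of any polynomial in \emph{descendents}, that is, in slant products of Chern characters of the universal sheaf. Without strictly semistable sheaves it is the integral over the virtual class of the stack. For $r=1$ it is the integral over $S^{[c_2]}$.

We write $\pi$ for projection along $S$. For $x\in\CC$, let $\t^x$ be a formal trivial line bundle with first Chern class $x$. For $x\neq0$ and any $K$-theory class $V$, the class $e(V\t^x)=\sum_ix^{\rk V-i}c_i(V)$ is invertible.

A \emph{flavour} is a pair $(m_f,\alpha_f)\in\CC\times K^0(S)$. We write
\[\nu_f=\rk\alpha_f\,,\quad n_f=c_1(\alpha_f)\,,\quad\chi_f=\chi(\alpha_f,\O_S)\,,\quad H_{m,\alpha}(\E)=\frac1{e\big(\RHom(\alpha\t^m,\E)^\vee\big)}\,.\]
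Fix $r\geq1$, $\xi$, a number $t\in\CC$ and a finite list of flavours. Let $I$ be a set of fewer than $r$ of these flavours, each given by a line bundle. Put
\[c_0=\frac{t-\sum_{g\in I}m_g}{r-|I|}\,.\]
We always assume that $c_0$ and the $m_g$, $g\in I$, are distinct from each other and from the remaining masses. The remaining masses may coincide.

On $S\times M\times\prod_{g\in I}S^{[k_g]}$, where $M$ is one of the stacks of rank $r-|I|$, let
\[\E=\F\oplus\bigoplus_{g\in I}\J_g\,,\qquad \J_g=\mathcal I^{[k_g]}(n_g+\beta_g)\,\t^{m_g}\,.\]
Here $\F$ is the universal sheaf tensored by $\t^{c_0}$. Let $N$ be obtained from
\[\sum_f\RHom(\alpha_f\t^{m_f},\E)-\RHom(\E,\E)\]
by omitting the terms of weight zero. These are $\RHom(\alpha_g\t^{m_g},\J_g)$, $\RHom(\J_g,\J_g)$ and $\RHom(\F,\F)$. For a fibre $E$ of $\E$ with $\det E=\xi$, put
\begin{align*}
d&=r\chi-\chi(E)=c_2(E)-\xi(\xi-K)/2\,,\\
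\sigma&=(-1)^{rd+\sum_f\chi(\alpha_f,E)+\xi(\xi-K)/2+(r-1)\xi K+\chi r(r-1)/2}\,.
\end{align*}

\begin{definition}
Summing over all $\beta_g$, $k_g$ and $M$ with $\det E=\xi$, let
\[Z_I=\sum\sigma\,q^d\int_{M\times\prod_gS^{[k_g]}}\frac{\prod_{g\in I}\SW(\beta_g)\,e\big(\O(\beta_g)^{[k_g]}\big)}{e(N)}\,.\]
\end{definition}

This is a Laurent series by Bogomolov's inequality. Adding a flavour $(m,\alpha)$ outside $I$ inserts the factor $H_{m,\alpha}(\E)$. For $2r$ line bundles and $t=0$, the sign $\sigma$ is a constant times $(-1)^{rc_2}$. The precise meaning of \eqref{EqZ} is
\[\Z=q^{\xi(\xi-K)/2}\sum_{|I|<r}Z_I\,.\]

\begin{theorem}\textup{\cite[Section 7.5]{Mo}}\label{ThmMo}
Let $E$ have class $(r,\xi,c_2)$ with $r\geq2$, and let $P$ be a polynomial in descendents. After tensoring the class by a sufficiently high power of the polarization, we have
\begin{multline*}
\int_{M(r,\xi,c_2)}P=-\sum_{\beta,k}\SW(\beta)\Res_{s=0}s^{\chi(E)-1}ds\int_{M\times S^{[k]}}e\big(\O(\beta)^{[k]}\big)\\
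\times P(\J\oplus\F)\,\frac{e(\RHom(\J,\F))\,e(\RHom(\F,\J))}{e(R\pi_*\F\,\t^s)}\,.
\end{multline*}
Here $\J=\mathcal I^{[k]}(\beta)\t^{-s}$, the stack $M$ has the complementary class of rank $r-1$, and $\F$ is its universal sheaf tensored by $\t^{s/(r-1)}$.
\end{theorem}

The statement of \cite[Theorem 7.5.2]{Mo} is this formula iterated down to rank one. The form above follows by applying that statement to the classes of $E$ and of $\F$.

\section{Vacua}\label{SecVac}

Given $c\in\CC$ and $\lambda,b_f\in\CC^*$, define rational functions of $w$ by
\[x=c+\lambda(w+w^{-1})\,,\qquad y=w^r\prod_f(1-b_f/w)^{\nu_f}\,,\qquad\Delta=\frac{y-y^*}{w-w^{-1}}\,.\]
A star denotes the substitution $w\mapsto1/w$. Note that $\Delta$ is a function of $x$, and that
\begin{equation}\label{EqX}
x(P)-x(w)=\lambda P^{-1}(1-Pw)(1-P/w)\,.
\end{equation}
A \emph{vacuum} is a solution $(c,\lambda,b)$ of
\begin{equation}\label{EqVac}
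x(b_f)=m_f\,,\qquad rc+\lambda\sum_f\nu_fb_f=t\,,\qquad\lambda^{2r}\prod_f(b_f/\lambda)^{\nu_f}=q\,.
\end{equation}
For $Y=\lambda^ry$, the last two equations say that $Y=x^r-tx^{r-1}+\ldots$ at $w=\infty$, and that $YY^*=q\prod_f(m_f-x)^{\nu_f}$. A vacuum \emph{of type $I$} is a solution in Puiseux series in $q$ with $\lambda\to0$, $c\to c_0$, $b_f\to0$ for $f\notin I$, and $b_g\to\infty$ for $g\in I$.

\begin{lemma}\label{LemNodes}
There are $2(r-|I|)$ vacua of type $I$. For each of them, $\Delta$ has exactly $r-|I|-1$ pairs of zeros $u^{\pm1}$ with $x(u)\to c_0$, and one pair with $x(u)\to m_g$ for each $g\in I$. These zeros are simple.
\end{lemma}
\begin{proof}
The first equation of \eqref{EqVac} gives $b_f/\lambda$ for $f\notin I$, and $\lambda b_g$ for $g\in I$, as holomorphic functions of $(c,\lambda^2)$. Their values at $\lambda=0$ are $1/(m_f-c)$ and $m_g-c$. The second equation determines $c$, and the third says that $q$ is $\lambda^{2(r-|I|)}$ times a unit.

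Let $|w|\geq1$, with $x$ in a compact set that avoids the masses outside $I$. Then $y/y^*$ is a unit times $w^{2r}\prod_{g\in I}(1-b_g/w)/(1-b_gw)$. For bounded $w$ it tends to $w^{2(r-|I|)}$, which gives the first set of zeros. For large $w$ it is large, unless $w/b_g$ is near $1$ for some $g$. There it takes the value $1$ once, by Rouch\'e's theorem.
\end{proof}

Call these $r-1$ pairs \emph{active}, and choose a point $u_j$ in each. Every other pair of zeros or poles of $\Delta$ in $\CC^*$ has one member that tends to $0$. Call that member \emph{passive}. Let $D=\sum D_P[P]$ be the part of the divisor of $\Delta$ supported at the $u_j$ and the passive points. Define $\kappa$ by
\[\Delta=\kappa\prod_P(P+P^{-1}-w-w^{-1})^{D_P}\,.\]
For a divisor $\rho=\sum\rho_P[P]$ on $\CC^*$ with coefficients in $H^2(S,\ZZ)$, put
\[G(\rho)=\prod_{\{P,P'\}}(1-PP')^{\rho_P\rho_{P'}}\prod_P(1-P^2)^{\rho_P(\rho_P+K)/2}\,.\]
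The first product is over unordered pairs of distinct points. The definition is compatible with merging points. Finally, put
\begin{align*}
\rho&=\sum_fn_f[b_f]+KD+\sum_{j=1}^{r-1}\beta_j\big([u_j^{-1}]-[u_j]\big)\,,\\
A&=\kappa^{-1}\prod_P(P^{-1}-P)^{-D_P}\prod_{f<g}(1-b_fb_g)^{\nu_f\nu_g}\prod_f(1-b_f^2)^{\nu_f(\nu_f+1)/2}\,,\\
\dd&=(r^2-1)\chi-\xi^2+r\xi K+\sum_f(n_f\xi-r\chi_f)\,,
\end{align*}
and
\begin{equation}\label{EqW}
W=\lambda^{\dd}A^\chi\kappa^{\xi K}\prod_fy(b_f^{-1})^{-\chi_f}\sum_{\beta_1,\ldots,\beta_{r-1}}\prod_j\SW(\beta_j)\cdot G(\rho)\prod_PP^{-\rho_P\xi}\,.
\end{equation}
The pair $\{u_j,u_j^{-1}\}$ has exponent $\beta_j(K-\beta_j)=0$ in $G(\rho)$, and is omitted. By \eqref{EqSW}, $W$ is unchanged if $u_j$ is replaced by $u_j^{-1}$.

\begin{theorem}\label{ThmMain}
We have $Z_I=\frac12\sum W$, where the sum is over the vacua of type $I$.
\end{theorem}

The case $r=1$ is proved in Section~\ref{SecOne}. Assuming the theorem in rank $r-1$, we prove it in rank $r$ for $I\neq\emptyset$ in Section~\ref{SecMono}, and then for $I=\emptyset$ in Section~\ref{SecInst}.

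\begin{remark}\label{RemPassive}
Write $\kappa=\kappa_0\prod P^{D_P}$, with the product over the passive points. Then $\Delta/\prod_j(u_j+u_j^{-1}-w-w^{-1})$ equals $\kappa_0\prod((1-Pw)(1-P/w))^{D_P}$. The passive part of $D$ enters $W$ only through $\kappa_0$ and factors $1-PP'$. By Cauchy's formula, these contributions are holomorphic and invertible in families, as long as a contour separates the passive points from the active ones. Passive points may collide with each other or reach $0$.
\end{remark}

\begin{lemma}\label{LemTwist}
Let $\gamma$ be a line bundle. The substitution $(\alpha_f,\xi)\mapsto(\alpha_f\otimes\gamma,\xi+r\gamma)$ multiplies $W$ by
\[(-1)^{\gamma Kr(r-1)/2}q^{-\xi\gamma-r\gamma(\gamma-K)/2}\,.\]
This is also the factor by which $\sigma q^d$ changes under $E\mapsto E\otimes\gamma$.
\end{lemma}
\begin{proof}
The second claim is Riemann-Roch. For the first, $\rho$ increases by $\gamma\sum_f\nu_f[b_f]$, and $\chi_f$ by $n_f\gamma+\nu_f\gamma(\gamma+K)/2$. Use $\prod_f(1-Pb_f)^{\nu_f}=P^ry(P^{-1})$ and $y(u_j)=y(u_j^{-1})$. Then $W$ is multiplied by the stated power of $q$ and by $\Omega^{\gamma K}$, where
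\[\Omega=\kappa^r\prod_Py(P^{-1})^{D_P}\prod_{f<g}(1-b_fb_g)^{-\nu_f\nu_g}\prod_f(1-b_f^2)^{-\nu_f(\nu_f-1)/2}\,.\]
This is a rational function of the $b_f$, so we may take them generic. Write $B=\prod b_f^{\nu_f}$, $|\nu|=\sum\nu_f$ and $s=1+\deg D$.

Apply Weil reciprocity to $y$ and $y-y^*$, ignoring signs. The points of $\CC^*$ contribute
\[y(1)y(-1)\prod_Py(P^{-1})^{2D_P}\prod_fy(b_f^{-1})^{-\nu_f}=\pm\Omega^2\kappa^{-2r}B^r\,.\]
The points $\infty$ and $0$ contribute $\kappa^r$ and $\kappa^{|\nu|-r}B^{-s}$. Hence $\Omega^2\kappa^{|\nu|-2r}B^{r-s}=\pm1$. If $|\nu|<2r$, then $s=r$ and $\kappa=\pm1$. If $|\nu|=2r$, then $s=r$. If $|\nu|>2r$, then $s=|\nu|-r$ and $\kappa=\pm B$. In all cases $\Omega^4=1$, so $\Omega$ is constant. As all $b_f\to0$, we have $\kappa_0\to(-1)^{r-1}$ and $y(u_j)\to(-1)^j$. Therefore $\Omega=(-1)^{r(r-1)/2}$.
\end{proof}

\section{Rank one}\label{SecOne}

Let $r=1$. By Lemma~\ref{LemTwist} and a translation of $x$, we may assume $\xi=0$ and $t=0$. Then
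\begin{equation}\label{EqOne}
Z_\emptyset\prod_fm_f^{\chi_f}=\sum_k(-q)^k\int_{S^{[k]}}\prod_fe\big(((\alpha_f^\vee)^{[k]})^\vee\,\t^{m_f}\big)\,.
\end{equation}
The right-hand side makes sense on any surface. For fixed ranks $\nu_f$, its logarithm is a universal linear function of the Chern numbers of $S$ and the $\alpha_f$ \cite[Section 4]{EGL}. We may therefore compute it by localization on toric surfaces.

\subsection{The loop equation}
Let $\R$ be an Artinian local $\CC$-algebra, let $V\in\R[x]$ have nilpotent coefficients, and put $Q=\Lambda e^V$. Let $\epsilon_1,\epsilon_2$ be the weights of the coordinates on $\CC^2$, and let $\epsilon=\epsilon_1+\epsilon_2$. To the box $(i,j)$ of a partition $\eta$, with $i,j\geq1$, attach $\phi=(i-\frac12)\epsilon_1+(j-\frac12)\epsilon_2$. Define
\[\exp\frac{F(V)}{\epsilon_1\epsilon_2}=\sum_\eta\frac{\prod_{\phi\in\eta}(-Q(\phi))}{e(T_\eta\mathrm{Hilb})}\,,\qquad Y_\eta(x)=x\prod_{\phi\in\eta}\Big(1+\frac{\epsilon_1\epsilon_2}{(x-\phi)^2-\epsilon^2/4}\Big)\,.\]
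Write $\langle\,\cdot\,\rangle$ for the normalized average with these weights. Nekrasov's equation for the fundamental $qq$-character in rank one \cite{N} states that
\begin{equation}\label{EqLoop}
\Big\langle Y_\eta(x+\tfrac\epsilon2)+\frac{Q(x)}{Y_\eta(x-\frac\epsilon2)}\Big\rangle\quad\text{is polynomial in $x$}
\end{equation}
at each order in $\Lambda$. The poles cancel between partitions that differ by one box.

In this section all functions are expanded at $x=\infty$, $\Res$ is the coefficient of $dx/x$, and a prime is $\partial_x$. Writing a factor of $Y_\eta$ as $\exp(\epsilon_1\epsilon_2v_x(\phi))$, we have
\begin{equation}\label{EqShift}
\langle Y_\eta(x)^{\pm1}\rangle=x^{\pm1}\exp\frac{F(V\pm\epsilon_1\epsilon_2v_x)-F(V)}{\epsilon_1\epsilon_2}\,.
\end{equation}
The residue of \eqref{EqLoop} is
\begin{equation}\label{EqResLoop}
\Lambda\partial_\Lambda F=-\Res\big\langle Q(x)/Y_\eta(x-\tfrac\epsilon2)\big\rangle dx\,.
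\end{equation}
By induction on the order in $\Lambda$, these two equations show that $F$ has no poles in $\epsilon_1,\epsilon_2$. Expand
\[F=F_0+\epsilon F_1+\epsilon^2F_2+\epsilon_1\epsilon_2F_3+\ldots\,.\]
By homogeneity and nilpotence each $F_i$ is polynomial in $\Lambda$, and we set $\Lambda=1$.

Expand $\Gamma=\epsilon_1\epsilon_2\langle\sum_\phi(x-\phi)^{-1}\rangle$ and $\psi=\langle\log Y_\eta\rangle$ in the same way. The definitions give
\begin{equation}\label{EqVar}
\delta F=\Res\delta V\,\Gamma\,dx\,,\qquad\psi=\log x-\Big(1+\frac{\epsilon^2-2\epsilon_1\epsilon_2}{24}\partial_x^2+\ldots\Big)\Gamma'\,.
\end{equation}
By \eqref{EqShift}, $\langle Y_\eta^{\pm1}\rangle=\exp(\pm\psi+\epsilon_1\epsilon_2B/2)$ through order two. Here $B$ is the second variation of $F_0$ in the direction $(x-\phi)^{-2}$. Put $Y=e^{\psi_0}$ and $Y^*=Q/Y$. Then \eqref{EqLoop} says that the following lie in $\R[x]$:
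\begin{gather}
Y+Y^*\,,\qquad (Y-Y^*)\psi_1+\tfrac12(Y+Y^*)\psi_0'\,,\label{EqL01}\\
(Y-Y^*)\big(\psi_2+\tfrac18\psi_0''+\tfrac12\psi_1\psi_0'\big)+(Y+Y^*)\big(\tfrac12\psi_1'+\tfrac12\psi_1^2+\tfrac18\psi_0'^2\big)\,,\label{EqL2}\\
(Y-Y^*)\psi_3+\tfrac12(Y+Y^*)B\,.\label{EqL3}
\end{gather}
We have $Y=x+O(x^{-1})$, and $\psi_i=O(x^{-2})$ for $i>0$. Induction on powers of the maximal ideal shows that these conditions determine $Y$ and the $\psi_i$.

\subsection{The solution}
Put $x=c+\lambda(w+w^{-1})$. For a Laurent polynomial $h=\sum h_kw^k$, write $h_\pm$ for its parts of positive and negative degree, and $\|h\|=\sum_{k>0}kh_k^2$. There are unique $c\equiv0$ and $\lambda\equiv1$, modulo the maximal ideal, with $\lambda^2=e^{V_0}$ and $c=\lambda V_1$.

We work in $\R[w^{\pm1},(w^2-1)^{-1}]$, and call a function even or odd according to its behaviour under $w\mapsto1/w$. An even function with at most simple poles at $w=\pm1$ lies in $\R[x]$. It follows that
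\[Y=\lambda we^{V_-}\,,\]
and that $Y^*$ has the same meaning as in Section~\ref{SecVac}.

For a variation $\delta V=h'$, the function $\delta\psi_0=(h_-)'$ satisfies $\delta\psi_0+\delta\psi_0^*=\delta V$. So it solves the linearization of the first condition in \eqref{EqL01}, and $\delta\Gamma_0=-h_-$. For $\delta V=1/(x(b)-x)$ with $b$ small, \eqref{EqX} gives
\begin{equation}\label{EqTwoPt}
\delta\Gamma_0=\log(1-b/w)\,,\qquad\text{and hence}\qquad B=-\lambda^{-2}(w-w^{-1})^{-4}\,.
\end{equation}
Define
\[e^U=\frac{Y-Y^*}{(w-w^{-1})\,e^{V/2}}\,,\qquad\Theta=\log\frac Y{Y^*}\,,\qquad C=\frac{Y+Y^*}{Y-Y^*}\,.\]
Then $C\Theta'=2\big(\log(w-w^{-1})+U\big)'$. We claim that
\begin{equation}\label{EqG1}
\Gamma_1=\tfrac12\log(1-w^{-2})+U_-\,.
\end{equation}
Indeed, this gives $\psi_1=\hat\psi-C\Theta'/4$, where $\hat\psi$ is the odd function with
\[\hat\psi\,dx=\tfrac12\Big(1+\sum_k|k|U_kw^k\Big)\frac{dw}w\,.\]
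The second expression in \eqref{EqL01} becomes $(Y-Y^*)\hat\psi+(Y+Y^*)V'/4$, which is in $\R[x]$.

\begin{lemma}\label{LemF}
Write $\bar U=U|_{w=1}+U|_{w=-1}$ and $\bar V=V|_{x=0}-V_0$. Then
\begin{align*}
F_2&=\tfrac5{24}\bar U-\tfrac12U_0-\tfrac12\|U\|-\tfrac1{12}\|V\|-\tfrac1{24}\bar V\,,\\
F_3&=-\tfrac1{24}\bar U+\tfrac1{24}\|V\|+\tfrac1{12}\bar V\,.
\end{align*}
\end{lemma}
\begin{proof}
First let $V=V_0+\log((1-bw)(1-b/w))$. Then $Q$ is linear, so $F=-Q(\epsilon/2)$ by \eqref{EqResLoop}, and $F_2=F_3=0$. Also $U_0=\bar V=0$ and $\bar U=4\|U\|=\|V\|$, so the formulas hold.

Any $V$ can be joined to one of this form by varying only the $V_k$ with $|k|\geq2$. This keeps $c$ and $\lambda$ fixed. It is enough to compare the two sides under such a variation $\delta V=h'$. By \eqref{EqVar},
\[\delta F_2=\Res h\psi_2\,dx-\tfrac1{24}X\,,\qquad\delta F_3=\Res h\psi_3\,dx+\tfrac1{12}X\,,\]
where
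\[X=\Res h(\psi_0-\log x)''dx=-\Res\delta V\,d(\psi_0-\log x)=\delta\big(\bar V+\tfrac12\|V\|\big)\,.\]
Since $\psi_2,\psi_3=O(x^{-2})$, in the first terms we may replace $h$ by the odd function $\tilde h=h_+-h_-$. It satisfies $\tilde h'=-\delta\Theta$, and $\tilde h/(Y-Y^*)\in\R[x]$. We also have $C\delta\Theta=2\delta U$. In the coordinate $\zeta=x-x(\pm1)$, it follows that
\begin{equation}\label{EqLocal}
C\tilde h=-\tfrac43\,\delta U|_{w=\pm1}\,\zeta+\ldots\,,\qquad C\Theta'=\zeta^{-1}+\ldots\,,\qquad B=-\tfrac1{16}\zeta^{-2}+\ldots\,.
\end{equation}
By \eqref{EqL3}, $\Res\tilde h\psi_3\,dx=-\frac12\Res C\tilde hB\,dx=-\frac1{24}\delta\bar U$. This proves the formula for $F_3$.

By \eqref{EqL2}, $\Res\tilde h\psi_2\,dx=-\Res\tilde h\Upsilon\,dx$ with
\[\Upsilon=\tfrac18\psi_0''+\tfrac12\psi_1\psi_0'+C\big(\tfrac12\psi_1'+\tfrac12\psi_1^2+\tfrac18\psi_0'^2\big)\,.\]
Substitute $\psi_0=(V+\Theta)/2$ and $\psi_1=\hat\psi-C\Theta'/4$, and use $C'=(1-C^2)\Theta'/2$. The odd part of $\Upsilon$ is
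\[C\Big(-\tfrac18(C\Theta')'+\tfrac1{32}(C\Theta')^2+O(\zeta^{-1})\Big)\,.\]
By \eqref{EqLocal} it contributes $\frac5{24}\delta\bar U$. The even part is $(\frac1{16}V'+\frac12C\hat\psi)'$. After integration by parts it contributes
\[-\tfrac1{16}\Res\delta\Theta\,dV-\Res\delta U\,\hat\psi\,dx=-\delta\big(\tfrac1{16}\|V\|+\tfrac12U_0+\tfrac12\|U\|\big)\,.\]
Adding these and $-X/24$ proves the formula for $F_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain} for $r=1$]
Take $\Lambda=q\prod m_f^{\nu_f}$ and $V=\sum\nu_f\log(1-x/m_f)$. By homogeneity, we may set $\Lambda=1$ and expand in the $1/m_f$. Then $c$, $\lambda$ and $Y$ are those of a vacuum, and the two vacua differ by $w\mapsto-w$.

The class $\alpha_f\otimes K^{1/2}$ has $\ch_1=\ell_f=n_f+\nu_fK/2$ and $\ch_2=\tau_f=\chi_f+\nu_f(K^2/8-\chi)$. At a fixed point of a toric surface, the potential is $V$ with $m_f$ shifted by the Chern roots of this class. Localization and \eqref{EqTwoPt} show that the logarithm of \eqref{EqOne} is
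\begin{multline*}
-\sum_f\tau_f\log\frac{Y(b_f^{-1})}{m_f}+\frac12\sum_{f,g}\ell_f\ell_g\log(1-b_fb_g)\\
+\sum_fK\ell_f\,\Gamma_1|_{w=1/b_f}+K^2F_2+(12\chi-K^2)F_3\,.
\end{multline*}
Regard $\nu$ and $\ell$ as divisors supported at the $b_f$. For divisors $a,a'$ write $(a,a')=\sum a_Pa'_{P'}\log(1-PP')$ and $(a)=\sum a_P\log(1-P^2)$. With $\tilde D=D-\nu/2$, we have
\begin{gather*}
U_0=\log\kappa_0\,,\quad U_-|_{w=1/b}=([b],\tilde D)\,,\quad\|U\|=-(\tilde D,\tilde D)\,,\quad\bar U=2\log\kappa_0+2(\tilde D)\,,\\
\|V\|=-(\nu,\nu)\,,\qquad\bar V=(\nu,\nu)-\sum_f\nu_f\log\frac{Y(b_f^{-1})}{m_f}\,.
\end{gather*}
Note that $\rho=\ell+K\tilde D$. Substituting \eqref{EqG1} and Lemma~\ref{LemF}, we obtain
\[-\sum_f\chi_f\log\frac{Y(b_f^{-1})}{m_f}+\tfrac12(\rho,\rho)+\tfrac12(K\rho)+\chi\big(\tfrac12(\nu,\nu)+\tfrac12(\nu)-(D)-\log\kappa_0\big)\,.\]
This is the logarithm of $W\prod m_f^{\chi_f}$, for either vacuum.
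\end{proof}

\section{The monopole branches}\label{SecMono}

\begin{proposition}\label{PropMono}
If Theorem~\ref{ThmMain} holds in rank $r-1$, then it holds in rank $r$ for $I\neq\emptyset$.
\end{proposition}

Choose $g\in I$. Write $a=m_g$, $\beta=\beta_g$, $k=k_g$, $\J=\J_g$ and $\E=\J\oplus\E'$. In this section a prime refers to rank $r-1$, with $I'=I\setminus\{g\}$ and $t'=t-a$, and the index $f$ runs over the flavours other than $g$.

We will express $Z_I$ through series of rank $r-1$, in a way that commutes with tensoring by a line bundle. Those series obey Lemma~\ref{LemTwist} by the hypothesis. So we may assume $\alpha_g=\O_S$, and then $\xi'=\xi-\beta$. Define the multiplicative class
\[\Psi(\J)=\prod_fH_{m_f,\alpha_f}(\J)\cdot e\big(\RHom(\J\oplus\J(-K),\E')^\vee\big)\,.\]
When $\SW(\beta)\neq0$, we have $d=d'+k$, $\chi(J)=\chi-k$ and
\[\chi(J,E')=(r-1)(\chi-k+\beta^2)-d'-\beta\xi'\,.\]
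Serre duality now gives
\begin{equation}\label{EqSplit}
\frac\sigma{e(N)}=(-1)^{\chi+\xi'K}\,\frac{\sigma'}{e(N')}\,H_{a,\O}(\E')\,\Psi(\J)\,.
\end{equation}

\subsection{Integrating over the Hilbert scheme}
Let $p\in S$ be a point, and put
\[O_\beta=\O(\beta)-\O\,,\quad\mathbf Y(x)=H_{x,-\O_p}(\E')\,,\quad\Xi(z)=\Psi(-\O_p\t^{a+z})=\frac{\prod_f(m_f-a-z)^{\nu_f}}{\mathbf Y(a+z)^2}\,.\]

\begin{lemma}\label{LemCurve}
Let $z$ be the power series in $q$ with $z=-q\,\Xi(z)$. Then
\[\sum_kq^k\int_{S^{[k]}}e\big(\O(\beta)^{[k]}\big)\Psi(\J)=\big(1-z\partial_z\log\Xi\big)^{\beta(\beta+K)/2}\,\Psi\big(\t^a+O_\beta\t^{a+z}\big)\,.\]
\end{lemma}
\begin{proof}
After division by $\Psi(\O(\beta)\t^a)$, each coefficient on either side is polynomial in $\beta$. So we may assume that $|\beta|$ contains a smooth connected curve $C$, say of genus $h$. Then $e(\O(\beta)^{[k]})$ is the class of $C^{(k)}$, and over it $\J=(\O+\O_C(\beta-\mathcal Z))\t^a$, with $\mathcal Z$ the universal divisor.

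Let $\eta$ and $\theta$ be the point class and the theta class on $C^{(k)}$. We have $\mathcal Z=k\,[p]+\gamma+\eta$, where $\gamma$ is the odd K\"unneth component and $\gamma^2=-2\theta[p]$ \cite[Chapter VIII]{ACGH}. As $H^3(S,\CC)=0$, it follows that
\[\ch\J=e^a\Big(1+e^{-\eta}\big(\ch O_\beta-(k+\theta)[p]\big)\Big)\,.\]
Hence $\Psi(\J)$ is the value of $\Psi(\t^a+O_\beta\t^{a+z})\,\Xi^k\exp(\theta\,\partial_z\log\Xi)$ at $z=-\eta$. Since $\int\eta^{k-i}\theta^i=i!\binom hi$, its integral is the coefficient of $z^k$ in
\[(-\Xi)^k\,(1-z\partial_z\log\Xi)^h\,\Psi(\t^a+O_\beta\t^{a+z})\,.\]
Lagrange inversion sums the series.
\end{proof}

Write $x_0=a+z$. By \eqref{EqSplit} and the lemma, the part of $Z_I$ with given $\beta$ is obtained by inserting the following class in $Z'_{I'}$:
\begin{multline}\label{EqInsert}
(-1)^{\chi+\xi'K}\,\SW(\beta)\,(1-z\partial_z\log\Xi)^{\beta^2}\prod_f(m_f-a)^{-\chi_f}(m_f-x_0)^{n_f\beta}\\
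\times H_{a,-\O(-K)}(\E')\,H_{x_0,-O_\beta-O_\beta(-K)}(\E')\,.
\end{multline}
Here $z$ and $\Xi$ still depend on the cohomology class $\mathbf Y$. A flavour $(x,\mp\O_p)$ does not change the vacua, and it multiplies $W'$ by $Y'(x)^{\pm1}$, evaluated on the sheet $|w|>1$. Apply the hypothesis with any number of such flavours, together with the two flavours in \eqref{EqInsert}. Then differentiate in the masses of the flavours of rank zero, at $a$. This shows that in the contribution of each vacuum we may replace $\mathbf Y$ by $Y'$, order by order in $q$.

It remains to prove that the $\beta$ part of $W$ equals the first line of \eqref{EqInsert} times $W'$, where $W'$ includes the two flavours of the second line.

\subsection{Changing sheets}
Take a vacuum of type $I$ and write $b=b_g$. Keep $c$, $\lambda$ and the $b_f$, and assign the point $b^{-1}$ to the flavour $(a,-\O(-K))$. By \eqref{EqX},
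\[Y=(x-a)Y'\,.\]
This gives a bijection with the vacua of type $I'$. The equation for $z$ becomes $Y=Y^*$. So $x_0=x(u)$, where $u$ is the small member of the active pair attached to $g$. In rank $r-1$ the point $u$ is passive.

The two new flavours have $(\nu_f,n_f,\chi_f)$ equal to $(-1,K,-\chi)$ and $(0,-2\beta,-\beta^2)$. Therefore
\[D'=D-[b^{-1}]\,,\quad\kappa'=-\kappa\,,\quad\rho=\rho'+\beta\big([u]+[u^{-1}]\big)\,,\quad\dd-\dd'=\sum_f(n_f\beta-\chi_f)\,.\]
The powers of $\lambda$ agree with \eqref{EqInsert}, so we set $\lambda=1$. We compare the remaining factors in three groups.

First, $y(b_f^{-1})=(m_f-a)\,y'(b_f^{-1})$ accounts for $\prod_f(m_f-a)^{-\chi_f}$.

Second, we have
\[y(b^{-1})=b^{-r}(1-b^2)\prod_f(1-bb_f)^{\nu_f}\,,\qquad y'(b)=\frac{b^r}{b-b^{-1}}\prod_f(1-b_f/b)^{\nu_f}\,.\]
Hence $A/y(b^{-1})=-A'y'(b)$, which accounts for $(-1)^\chi$.

Third, the exponent of $1-u^2$ is $K^2-\beta^2$ in both $G(\rho)$ and $G(\rho')$. By \eqref{EqX},
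\begin{align*}
\frac{\kappa^{\xi K}G(\rho)\prod P^{-\rho_P\xi}}{\kappa'^{\,\xi'K}G(\rho')\prod P^{-\rho'_P\xi'}}
&=(-1)^{\xi'K}\big(\kappa(u-u^{-1})\big)^{\beta^2}\prod_{P\neq u^{\pm1}}(x(P)-x_0)^{\beta\rho_P}\\
&=(-1)^{\xi'K}\big((u^{-1}-u)\,\partial_x\Delta(x_0)\big)^{\beta^2}\prod_f(m_f-x_0)^{n_f\beta}\,.
\end{align*}
The expression raised to the power $\beta^2$ is $\partial_x(y-y^*)$ at $w=u^{-1}$. As functions of $z=x-a$, we have $y=zy'$ and $y/y^*=-z/(q\,\Xi)$. So that expression equals $y'(u^{-1})(1-z\partial_z\log\Xi)$. The factor $y'(u^{-1})^{\beta^2}$ belongs to $W'$, and the rest completes the first line of \eqref{EqInsert}. This proves Proposition~\ref{PropMono}. \qed

\section{The instanton branch}\label{SecInst}

We will join the monopole branch to the instanton branch by a family of vacua. Active zeros can collide in this family. The next two lemmas show that collisions do no harm.

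\begin{lemma}\label{LemReg}
Let $\mathcal V\subset\CC^*$ be open and invariant under inversion, and let $g\colon\mathcal V\to\mathrm{Hom}(H^2(S,\ZZ),\CC^*)$ be holomorphic. Put $\rho=\sum_j\big((K-\beta_j)[u_j]+\beta_j[u_j^{-1}]\big)$. Then
\[\Phi=\prod_j(u_j^{-1}-u_j)^{2-\chi}\sum_{\beta_1,\ldots,\beta_{r-1}}\prod_j\SW(\beta_j)\cdot G(\rho)\prod_Pg(P)^{\rho_P}\]
is holomorphic on $\mathcal V^{r-1}$. It is invariant under permuting and inverting the $u_j$.
\end{lemma}
\begin{proof}
Invariance follows from \eqref{EqSW}. Poles can occur only along $u_i=u_j^{\pm1}$ and $u_j=\pm1$. Each of these hypersurfaces is fixed by a reflection. So an invariant function with at most simple poles along them is holomorphic.

Below, $v$ runs over the tuples with $v_j=u_j^{\pm1}$. A blow-up with exceptional curve $E$ multiplies $\Phi$ by
\[\sum_v\prod_{i\leq j}(1-v_iv_j)^{-1}\prod_jg(v_j)^E\,,\]
which is holomorphic by the above. So assume that $S$ is minimal. In the general type case,
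\[\Phi=\sum_v\prod_{i<j}(1-v_iv_j)^{K^2}\prod_j(1-v_j^2)^{K^2+2-\chi}\,v_j^{\chi-2}\,g(v_j)^K\,.\]
Noether's inequality implies $K^2\geq\chi-3$, so the poles are again at most simple. For K3 and elliptic surfaces, $G(\rho)=1$ and the sum is a product over $j$. There is no pole if $\chi=2$. Otherwise the $j$th factor is divisible by $(1-g(u_j^{-1})^F/g(u_j)^F)^{\chi-2}$, which cancels the pole at $u_j=\pm1$.
\end{proof}

The same proof applies when $g$ depends holomorphically on parameters.

\begin{lemma}\label{LemJac}
Regard $m_f$, $t$ and $q$ as functions of $(c,\lambda,b)$ by \eqref{EqVac}. Modulo the $dm_f$,
\[dt\wedge d\log q\equiv\pm\frac{2\,\Delta(1)\Delta(-1)}{\prod_f(1-b_f^2)^{\nu_f}}\,dc\wedge d\log\lambda\,.\]
Moreover $dm_f\equiv\lambda(1-b_f^{-2})\,db_f$ modulo $dc$ and $d\lambda$.
\end{lemma}
\begin{proof}
The last claim is clear. Eliminating the $db_f$ gives
\[d\log q\equiv2\mu_0\,d\log\lambda+\mu_1\,dc/\lambda\,,\qquad dt\equiv\mu_0\,dc+2\mu_1\,d\lambda\,,\]
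where $\mu_0=r+\sum\nu_fb_f^2/(1-b_f^2)$ and $\mu_1=\sum\nu_fb_f/(1-b_f^2)$. Now $\mu_0\pm\mu_1$ is the value of $w\partial_w\log y$ at $w=\pm1$, which is $\pm\Delta(\pm1)/y(\pm1)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{ThmMain}]
Let $r\geq2$ and $I=\emptyset$, and translate so that $t=0$. We compare the coefficients of one power $q^d$. By Lemma~\ref{LemTwist}, we may tensor by a power of the polarization. So assume that Theorem~\ref{ThmMo} applies and that $k=r\chi-d\geq1$.

Add a flavour $(m_0,\alpha_0)=(a,\O_S)$, and mark the quantities of the enlarged theory by $+$. With $s=-a$, Theorem~\ref{ThmMo} reads
\begin{equation}\label{EqMoRes}
[q^d]Z_\emptyset=-\Res_{a=0}a^{k-1}\,[q_+^d]Z^+_{\{0\}}\,da\,.
\end{equation}

Write $b=b_0$, and consider the product of punctured discs
\[\mathcal U=\{0<|\lambda|<\delta,\ 0<|\lambda b|<\delta\}\]
with $\delta$ small. The equations $t=0$ and $x(b_f)=m_f$ determine $c$ and small $b_f$, for $f\neq0$, as holomorphic functions of $(\lambda,\lambda b)$. Then \eqref{EqVac} defines functions
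\[a=\lambda\Big(b^{-1}+\frac{r-1}r\,b+O(\lambda)\Big)\,,\qquad q_+=\lambda^{2r-1}b\cdot(\text{unit})\]
on $\mathcal U$. Fix $0<\varrho<\min_{f\neq0}|m_f|$. For small $\delta$, the ratio $y/y^*$ is large on the contour $|x|=\varrho$, $|w|>1$, uniformly on $\mathcal U$. So $\Delta$ has a constant number of pairs of zeros with $|x|<\varrho$. This number is $r-1$, by Lemma~\ref{LemNodes}. Taking these as the active pairs defines $W^+$ on $\mathcal U$.

The factors $1-bb_f$ and $1-b^2$ cancel in $A/y(b^{-1})$, leaving $b^r$. Since $n_0=0$, the point $b$ does not otherwise occur in \eqref{EqW}. Also, $\Delta(1)\Delta(-1)$ is a unit times $\prod_j(u_j^{-1}-u_j)^2$. By Remark~\ref{RemPassive} and Lemma~\ref{LemReg}, the function $\Delta(1)\Delta(-1)W^+$ is holomorphic. By Lemma~\ref{LemJac}, and since $\partial t/\partial c\neq0$, the form $da\wedge d\log q_+$ is divisible by $\Delta(1)\Delta(-1)$. Hence
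\[\omega=\tfrac12\,W^+a^{k-1}q_+^{-d}\,da\wedge d\log q_+\]
is holomorphic on $\mathcal U$. We compute $(2\pi i)^{-2}\int\omega$ over a torus, oriented by $d\log b\wedge d\log\lambda$, in two ways.

Over a small circle $|a|=a_0$, the vacua of type $\{0\}$ are parametrized by $(a,\lambda)$, with $\lambda b=ra/(r-1)+O(\lambda^2)$. Those with $|\lambda|$ equal to a sufficiently small constant form a cycle homologous to the torus. Integrate first over $\lambda$, and apply Proposition~\ref{PropMono}. The result is $\Res_{a=0}a^{k-1}[q_+^d]Z^+_{\{0\}}\,da$.

On the other hand, fix $|\lambda|$ and let $b\to0$. Then $aq_+$ and $a^{r\chi}W^+$ extend holomorphically to $b=0$. There they equal the functions $q$ and $W$ of the original theory. We have
\[\omega=\tfrac12\,(a^{r\chi}W^+)\,(aq_+)^{-d}\,d\log a\wedge d\log(aq_+)\,,\]
and $a$ has a simple pole at $b=0$. So the result is $-[q^d]\,\frac12\sum W$, summed over the vacua of type $\emptyset$. Comparison with \eqref{EqMoRes} finishes the proof.
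\end{proof}

\section{Proof of Theorems A and B}\label{SecAB}

From now on, the flavours are $2r$ line bundles and $t=0$. Then \eqref{EqVac} becomes \eqref{EqVacIntro}. For $q\neq1$, the function $\Delta$ is a polynomial of degree $r-1$ in $x$. So all its zeros are active, $\kappa=(-1)^{r-1}(1-q)$, and $W$ is a single rational function of $(\lambda,b)$.

\begin{proof}[Proof of Theorem~\ref{ThmA}]
For generic $m$, the first $2r$ equations of \eqref{EqVacIntro} define a smooth affine curve $\mathcal C$, with a function $q=\prod b_f$. We determine its ends.

Suppose that $(c,\lambda)$ is unbounded at an end. Rescale $(c,\lambda,m)$ so that $m\to0$ and $(c,\lambda)$ has a nonzero limit. If the limit of $\lambda$ is nonzero, all $b_f$ tend to $b^{\pm1}$ for a single $b$, and $\sum b_f\to r(b+b^{-1})$. This forces $q\to1$. If it is zero, each $\lambda b_f$ tends to $0$ or $-c$, and each case occurs $r$ times. In the first case $\lambda/b_f\to-c$, so again $q\to1$.

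At any other end, $\lambda\to0$ and $c$ has a finite limit $c_*$. Let $I$ be the set of $f$ for which $\lambda b_f$ has a nonzero limit. That limit is $m_f-c_*$, so $(r-|I|)c_*+\sum_{f\in I}m_f=0$. By genericity, $|I|\neq r$ and $c_*$ is not a mass. Hence $q$ is a unit times $\lambda^{2(r-|I|)}$.

It follows that $\mathcal C$ is finite over $\CC\setminus\{0,1\}$, and that the solutions near $q=0$ are exactly the vacua of the types $I$ with $|I|<r$. Theorem~\ref{ThmMain} now gives the formula for $\Z$. It is a trace, and hence rational.

For the poles, consider a point of $\mathcal C$ with $q\neq1$. We have $b_fb_g\neq1$ for $f\neq g$, because the masses are distinct. The total exponent of $1-b_f^2$ in $W$ is $\chi-\chi_f+n_f(n_f+K)/2=0$. Also,
\[\Delta(b_f)=b_f^{1-r}\prod_{g\neq f}(1-b_fb_g)\neq0\,,\]
so no $b_f$ equals a $u_j^{\pm1}$. By Lemma~\ref{LemReg}, $\Delta(1)\Delta(-1)W$ is holomorphic at our point. By Lemma~\ref{LemJac}, $dq$ is divisible by $\Delta(1)\Delta(-1)$ on $\mathcal C$. So $W\,dq$ is holomorphic. The trace of a holomorphic $1$-form under a finite map is holomorphic, which proves the claim.
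\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
The map $b_f\mapsto b'_f=b_f^{-1}$, with $\lambda$ fixed, takes the solutions of \eqref{EqVacIntro} for $(m,q)$ bijectively to those for $(m',q^{-1})$. We have $y'=y^*/q$, so we may take $u'_j=u_j^{-1}$. Then
\[\kappa'=-\kappa/q\,,\qquad A'=q^{-2r}A\,,\qquad y'(1/b'_f)=y(1/b_f)/q\,.\]
The exponent $\dd=(r^2-1)\chi+\xi\xi'-r\sum\chi_f$ is unchanged. For the same $\beta_j$, the divisor $\rho'$ is the image of $\rho$ under inversion. Its degree $R=\xi+\xi'-K$ does not depend on the $\beta_j$, and
\[G(\rho')=(-1)^{R(R+K)/2}\,G(\rho)\prod_PP^{-\rho_P(\xi+\xi')}\,.\]
So the sum over the $\beta_j$ in \eqref{EqW} changes only by this sign. Collecting factors,
\[W'=(-1)^{R(R+K)/2+\xi'K}\,\kappa^{(\xi'-\xi)K}\,q^{\sum_f(\chi_f-\chi)-\xi'K}\,W\,.\]
Now apply Theorem~\ref{ThmA}.
\end{proof}

\section{Proof of Theorem C}\label{SecC}

Let $r=2$ and $n_1=0$. There is one active pair $u^{\pm1}$, and \eqref{EqW} becomes
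\begin{multline}\label{EqW2}
W=\lambda^\dd(q-1)^{\xi K-\chi}\,\frac{(1-u^2)^{K^2}}{(u^{-1}-u)^\chi}\prod_fb_f^{2\chi_f-n_f\xi}\prod_{f<g}(1-b_fb_g)^{\chi+n_fn_g-\chi_f-\chi_g}\\
\times\sum_\beta\SW(\beta)(-u^{-2})^{\beta K}u^{(2\beta-K)\xi}\prod_f(1-b_fu)^{n_f(K-\beta)}(1-b_f/u)^{n_f\beta}\,.
\end{multline}
We will rewrite this on a maximal torus of $\mathrm{Spin}(8)$.

For $\theta\in\CC^4$ put $s=\frac12\sum\theta_f$, and consider the twelve linear forms
\[v_f=\theta_f\,,\qquad s_f=(T\theta)_f\,,\qquad c_f=s-\theta_f\qquad(f=1,\ldots,4)\,.\]
Up to sign, these are the weights of the three $8$-dimensional representations. Note that $s_1=s$. The orthogonal involution $T$ exchanges $v_f$ and $s_f$, negates $c_1$, and fixes $c_2,c_3,c_4$. It acts on the torus $\mathbb T$ whose characters are generated by $e^s$ and the $e^{\theta_f}$.

Put $P_v=\prod\sinh v_f$ and $C_v=\sum\cosh2v_f$, and similarly for the other two families. Expanding the products gives
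\[8P_v=C_s-C_c\,,\qquad8P_s=C_v-C_c\,,\qquad8P_c=C_s-C_v\,.\]
In particular $P_v=P_s+P_c$.

For $(\theta,\mu)\in\mathbb T\times\CC^*$, set
\[b_f=-\frac{\sinh v_f}{\sinh c_f}\,,\qquad u=e^{-s}\,,\qquad\lambda=\frac\mu{\sinh s}\,.\]
The addition formulas give
\begin{equation}\label{EqTrig}
\begin{gathered}
1-b_fu^{\pm1}=e^{\mp\theta_f}\frac{\sinh s}{\sinh c_f}\,,\qquad1-b_fb_g=\frac{\sinh s\,\sinh(s-\theta_f-\theta_g)}{\sinh c_f\,\sinh c_g}\,,\\
q=P_v/P_c\,,\qquad1-q=-P_s/P_c\,.
\end{gathered}
\end{equation}
The first identity shows that $y(u)=y(u^{-1})$, so $u$ is indeed a zero of $\Delta$. It also recovers $e^{2\theta_f}$ from $(b,u)$. So $(\theta,\mu)\mapsto(\lambda,b)$ is dominant and generically finite.

We have $b_f=\cosh s-\sinh s\coth c_f$ and $b_f^{-1}=\cosh s-\sinh s\coth v_f$. Hence the equations \eqref{EqVacIntro} for the masses take the form
\begin{equation}\label{EqMass}
\sum_fm_f\,d\theta_f=-\mu\,d\log q\,.
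\end{equation}
Extend $T$ to a birational involution of $\mathbb T\times\CC^*$ by requiring it to fix $\mu P_s$. By \eqref{EqTrig}, it sends $q$ to $1-q$ and $\mu$ to $-\mu(1-q)/q$. So it preserves the right-hand side of \eqref{EqMass}, and therefore sends $m$ to $Tm$.

Put $\ell_f=n_f+(K-\xi)/2$ and $|\ell|^2=\sum\ell_f^2$. The data $(\xi'',n'')$ of the theorem are those with $\ell''=T\ell$. We have $\dd=K^2-5\chi-|\ell|^2$. Substitute \eqref{EqTrig} in \eqref{EqW2}, using
\begin{align*}
2\chi_f-n_f\xi&=2\chi+\ell_f^2-\ell_1^2\,,\qquad\xi(\xi-K)/2=2\ell_1^2-K\ell_1\,,\\
\chi+n_fn_g-\chi_f-\chi_g&=-\chi-\tfrac12(\ell_f-\ell_g)^2-\tfrac12K(n_f+n_g)\,.
\end{align*}
Collecting the exponent of each hyperbolic sine, we obtain
\begin{multline}\label{EqTri}
q^{\xi(\xi-K)/2}\,W=\pm\,2^{K^2-\chi}\,(\mu P_s)^\dd\,P_v^{p_v}P_s^{p_s}P_c^{p_c}\prod_\varpi\big(\sinh\varpi(\theta)\big)^{\varpi(\ell)^2}\\
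\times\sum_\beta(-1)^{\beta K}\,\SW(\beta)\exp\Big((2\beta-K)\sum_f\theta_f\ell_f\Big)\,.
\end{multline}
Here $\varpi$ runs over the twelve forms, and
\begin{gather*}
p_v=2\chi+v_1(\ell)\big(v_1(\ell)-K\big)\,,\qquad p_s=2\chi+s_1(\ell)\big(s_1(\ell)-K\big)\,,\\
p_c=6\chi-K^2+\tfrac12|\ell|^2-p_v-p_s\,.
\end{gather*}
The total exponent of each hyperbolic sine is an integer, and the sign does not depend on $(\theta,\mu)$.

Apply $T$ to $(\theta,\mu)$ and to $\ell$ at the same time. This fixes $\mu P_s$, $\dd$, $p_c$ and the sum over $\beta$. It exchanges $p_v$ with $p_s$, and it permutes the twelve forms up to sign. So \eqref{EqTri} changes at most by a constant sign.

By Theorem~\ref{ThmA}, $\Z$ is a fixed multiple of the sum of \eqref{EqTri} over the fibre of $\mathbb T\times\CC^*$ above a generic point $(m,q)$. The involution maps this fibre bijectively to the fibre above $(Tm,1-q)$. This proves Theorem~\ref{ThmC}. \qed

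\end{document}
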